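\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\pH}{{}^{\mathfrak p}\mathcal{H}}
\newcommand{\ptau}{{}^{\mathfrak p}\tau}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcY}{\mathcal{Y}}
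\newcommand{\Dol}{\mathcal{M}_{\mathrm{Dol}}}
\newcommand{\Wl}{W^{\mathrm{lim}}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ov}[1]{\overline{#1}}

\title{The reverse $P=W$ identity for rank two character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The traces along a pants decomposition make a rank two character variety into an algebraic integrable system. We prove that its perverse Leray filtration is the limit weight filtration of the Higgs moduli space as the curve is pinched along the decomposition. This is the $P=W$ identity with the Betti and Dolbeault sides exchanged. It holds for $\SL_2$ and $\PGL_2$, in every genus and for any number of punctures with generic monodromy of finite order. In particular, the Hodge numbers of the Higgs moduli space, and those of its isotypic components, can be read from the character variety. The proof combines a gluing formula from Springer theory with an antiholomorphic involution.
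\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Non-Abelian Hodge theory (\cite{Hi}, \cite{Si1}) gives a homeomorphism between the moduli space $\Dol$ of Higgs bundles on a curve and a character variety $X$. Their common cohomology carries two different Hodge structures, and so topological mirror symmetry comes in two versions. The Dolbeault one was proposed by T. Hausel and M. Thaddeus \cite{HT1} and proved by M. Groechenig, D. Wyss, and P. Ziegler \cite{GWZ}; see \cite{GO} for parabolic bundles of low rank. The Betti one was proposed in \cite{Ha}. L. de Amorin and M. Mereb \cite{dAM} established it, one isotypic component at a time, for the $E$-polynomials of type A character varieties with a generic regular semisimple puncture.

The $P=W$ identity passes from one Hodge structure to the other in one direction. It says that the weight filtration of $X$ is the perverse filtration of the Hitchin map of $\Dol$. M. de Cataldo, T. Hausel, and L. Migliorini \cite{dCHM} discovered it and proved it in rank two. It is now known for $\GL_n$ (\cite{MS}, \cite{HMMS}), and T. Su \cite{Su} has recently treated reductive groups. Here we consider the opposite direction: which structure on $X$ records the Hodge numbers of $\Dol$? The Hodge filtration of $\Dol$ moves with the curve while $X$ does not, so we let the curve degenerate and ask for the limit weight filtration. In rank two, we show that it is again the perverse filtration of an integrable system, this time on $X$.

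Let $\Sigma$ be a compact oriented surface of genus $g$ with $k\geq0$ boundary components, and assume that $d=3g-3+k\geq1$. Fix a sign $\varepsilon$ and roots of unity $\mu_1,\ldots,\mu_k\neq\pm1$. We require them to be generic, meaning that
\begin{equation}\label{generic}
\mu_1^{\pm1}\cdots\mu_k^{\pm1}\neq\varepsilon\quad\text{for every choice of signs.}
\end{equation}
Let $\mathcal{C}_j\subset\SL_2(\C)$ be the conjugacy class with eigenvalues $\mu_j^{\pm1}$, and set
\[X=\Big\{(x,y,z)\in\SL_2(\C)^{2g}\times\prod_j\mathcal{C}_j:\ [x_1,y_1]\cdots[x_g,y_g]z_1\cdots z_k=\varepsilon\Big\}/\!\!/\SL_2(\C).\]
This is a smooth affine variety of dimension $2d$. For $k=0$ and $\varepsilon=-1$ it is the twisted character variety of \cite{dCHM}. For $k=1$ and $\varepsilon=1$ it belongs to the family of \cite{dAM}. Let $\ov\Sigma$ be the closed surface obtained by capping off $\Sigma$. The group $\Gamma=H^1(\ov\Sigma,\pm1)$ acts on $X$, and $X/\Gamma$ is the $\PGL_2$-character variety.

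Choose a pants decomposition $(\gamma_e)_{e\in E}$ of $\Sigma$. It has $d$ curves, and defines the complex Fenchel--Nielsen map
\[f:X\to\mcA=\A^d,\qquad f=(\tr\gamma_e)_{e\in E},\]
which is an integrable system by work of W. Goldman \cite{Go}. It is not proper, and its general fiber is $(\C^\times)^d$. Let $P$ be its perverse Leray filtration. Concretely, $P_qH^n(X)$ consists of the classes that vanish on the preimage of a general affine subspace of dimension $n-q-1$.

The same decomposition determines a family of pointed curves $C_t$ over a punctured disc in which all the $\gamma_e$ are pinched. The cohomology of the corresponding spaces $\Dol$ of strongly parabolic $\SL_2$-Higgs bundles is a variation of pure Hodge structures. Let $\Wl$ be the weight filtration of its limit.

\begin{thm}\label{main}
For any generic data as above and any pants decomposition of $\Sigma$,
\[P_qH^*(X)=\Wl_{2q}H^*(\Dol)=\Wl_{2q+1}H^*(\Dol)\]
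for every $q$.
\end{thm}

Taking $\Gamma$-invariants gives the statement for $\PGL_2$. The limit is of Hodge--Tate type, so the theorem answers the question above.

\begin{coro}\label{hodge}
For any character $\kappa$ of $\Gamma$ and any $p,q$,
\[h^{p,q}(\Dol)_\kappa=\dim\gr^P_qH^{p+q}(X)_\kappa.\]
\end{coro}

Thus, in rank two, the isotypic $E$-polynomials of both versions of mirror symmetry come from two filtrations on the Betti side: the weight filtration and $P$. Another consequence concerns $f$ alone. Let $D$ be the product of the Dehn twists along the $\gamma_e$. Then $D^2$ acts unipotently on $H^*(X)$, and we put $N=\frac12\log D^2$.

\begin{coro}\label{lefschetz}
The filtration $P$ is multiplicative, $NP_q\subset P_{q-1}$, and
\[N^{q-p}:\gr^P_qH^{p+q}(X)\longrightarrow\gr^P_pH^{p+q}(X)\]
is an isomorphism for $q\geq p$.
\end{coro}

That a Leray filtration should compute a monodromy filtration is a familiar expectation in SYZ mirror symmetry; see M. Gross \cite{Gr}. The closest theorem we know is due to A. Harder, Z. Li, J. Shen, and Q. Yin \cite{HLSY}, for Lagrangian fibrations of compact hyperk\"ahler manifolds. There, as in $P=W$, the fibration is proper. For $f$ there is neither a decomposition theorem nor a relative hard Lefschetz theorem. Our replacement is a parity statement. Let $r$ be a reflection of $\Sigma$ that exhibits each pair of pants as the double of a hexagon. Let $\rho$ be the antiholomorphic involution of $X$ given by pulling back along $r$ and conjugating.

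\begin{thm}\label{parity}
The involution $\rho$ acts on $\gr^P_qH^*(X)^\Gamma$ by $(-1)^q$.
\end{thm}

To prove it, we compare $X$ with a stack in which the pairs of pants are glued only along eigenlines. That stack is stratified by the relative positions of the lines, an idea we borrow from A. Mellit's cell decomposition \cite{Me}. The comparison is a form of Springer theory. It needs some care because, as S. Gunningham showed \cite{Gu}, the Mackey formula does not split in the derived category. Parity then bounds the effect of the tautological classes on $P$, and shows that $P$ is unchanged by flips of the pants decomposition. Together with Hitchin's description of the fixed loci in $\Dol$, this gives the invariant part of Theorem \ref{main}. The other isotypic components are computed directly.

Our results are limited to rank two. In higher rank the traces along the $\gamma_e$ are too few to form an integrable system. It is natural to ask whether Theorem \ref{main} holds after adding the network functions of \cite{CGT}. We do not prove this.

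Section \ref{sec:prelim} collects the known results that we use. Section \ref{sec:gluing} proves the gluing formula, and Section \ref{sec:pants} applies it to obtain Theorem \ref{parity}. Sections \ref{sec:inv} and \ref{sec:var} prove Theorem \ref{main} for the trivial and the non-trivial characters of $\Gamma$, respectively. The corollaries are deduced at the end.

\section{Preliminaries}\label{sec:prelim}

\subsection{Perverse and monodromy filtrations}

Coefficients are rational and functors are derived. We use perverse sheaves \cite{BBD} and mixed Hodge modules \cite{Sa}, also on quotient stacks \cite{Tu}. For a morphism $h:X\to\A^m$, put
\[P_qH^n(X)=\operatorname{Im}\big(H^n(\A^m,\ptau_{\leq q+m}h_*\Q)\to H^n(X)\big).\]
By \cite{dCM}, this is the kernel of the restriction to the preimage of a general affine subspace of dimension $n-q-1$. For $h=f$ it follows that
\begin{equation}\label{trivial}
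P_qH^n(X)=0\ \text{ if }q<n-d,\qquad\text{and}\qquad H^t(X)\cdot P_q\subset P_{q+t}.
\end{equation}
By Verdier duality, the perverse Leray spectral sequence of $f$ is dual to
\begin{equation}\label{ss}
H^*_c(\mcA,\pH^m(f_!\Q))\Longrightarrow H^*_c(X),
\end{equation}
with $\gr^P_q$ corresponding to $m=3d-q$.

The monodromy filtration of a nilpotent operator $N$ on $H^n$ is the unique increasing filtration $M$ with $NM_l\subset M_{l-2}$ and $N^l:\gr^M_{n+l}\simeq\gr^M_{n-l}$ for $l\geq0$. The non-Abelian Hodge homeomorphism is continuous in families of curves \cite{Si2}. As the $\mu_j$ have finite order, this applies in our setting by working equivariantly on a Galois cover. Hence the monodromy of $H^*(\Dol)$ around $t=0$ is $D$, and $\Wl$ is the monodromy filtration of $N$ \cite{Sch}. So Theorem \ref{main} is equivalent to the assertions about $N$ in Corollary \ref{lefschetz}.

\subsection{Rank two Higgs bundles}

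We regard the points of $X$ as local systems on $\Sigma\setminus\{o\}$ with monodromy $\varepsilon$ around an auxiliary point $o$. The universal adjoint local system is an orbifold bundle on $X\times\ov\Sigma$. The slant products of its second Chern class with $[\ov\Sigma]$, with $c\in H_1(\ov\Sigma)$ and with a point are classes
\[\alpha\in H^2(X),\qquad\psi(c)\in H^3(X),\qquad\beta\in H^4(X).\]
Let $h_j\in H^2(X)$ be the first Chern class of the square of the $\mu_j$-eigenline at the $j$-th boundary component. Fix a complex structure $C$ on $\ov\Sigma$.

\begin{thm}\label{known}
The following hold.
\begin{enumerate}
\item The ring $H^*(X)^\Gamma$ is generated by $\alpha$, $\beta$, the $\psi(c)$ and the $h_j$.
\item The fixed locus of $\C^\times$ in $\Dol$ consists of the moduli space $\mathcal N$ of stable parabolic bundles, which is smooth and projective of dimension $d$ if non-empty, and of $\Gamma$-covers of symmetric powers $\Sym^mC$.
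\item The ring $H^*(\Dol)$ has a $\Gamma$-stable filtration by ideals which are Hodge substructures. Its graded pieces are the modules $H^{*-2(d-m)}(F)(m-d)$, where $F$ runs over the loci in (2) and $m=\dim F$. The restriction to $\mathcal N$ is surjective.
\item The group $\Gamma$ acts trivially on $H^*(\mathcal N)$. For $\kappa\neq1$, the $\kappa$-part of the cohomology of the cover of $\Sym^mC$ is $\Lambda^mH^1(C,\Q_\kappa)$, where $\Q_\kappa$ is a local system of order two.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), see \cite{HT2} if $k=0$ and \cite{LL} in general. For the rest, see \cite[Section 7]{Hi} if $k=0$, and \cite{BY}, \cite{NS}, \cite{Ni} in general.
\end{proof}

By \cite{Mac}, $H^*(\Sym^mC)$ is generated by a copy $\xi(H_1(C))$ of $H^1(C)$ and a divisor class $\eta$. Let $\theta\in\Lambda^2H^1(C)$ be the theta class. Over the cover of $\Sym^mC$, the universal bundle is a sum of two line bundles. The Higgs field identifies their ratio with the line bundle of the universal divisor, twisted by an orbifold line bundle from $C$. Squaring its first Chern class shows that, up to non-zero constants,
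\begin{equation}\label{restriction}
\alpha\ \text{restricts to}\ b\eta-\theta,\qquad\psi(c)\ \text{restricts to}\ \eta\,\xi(c).
\end{equation}
Here $b$ is the parabolic degree of the ratio, which is non-zero by stability.

The mapping class group fixes $\alpha$, $\beta$ and the $h_j$, and $\psi$ is equivariant. So the relations among these generators are stable under $\Sp_{2g}(\Z)$. By Zariski density, the algebraic group $\Sp=\Sp(H_1(\ov\Sigma))$ acts on the ring $H^*(X)^\Gamma$.

\subsection{Reflections}\label{sec:reflections}

Let $V$ be the set of pairs of pants, so that $(V,E)$ is the dual graph and $|V|=2g-2+k$. Take a hexagon for each $v\in V$ and call its sides cuffs and seams, alternately. Glue the hexagons along cuffs, following the graph, to get an oriented surface. Its double along the seams is homeomorphic to $\Sigma$ with the given pants decomposition. Let $r$ be the reflection of this double, and place $o$ on a seam. We call a pants decomposition adapted to $r$ if it is the double of a decomposition of the same surface into hexagons.

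The involution $\rho$ preserves $X$ and normalizes $\Gamma$. It covers complex conjugation on $\mcA$, so it preserves $P$. Write $H_1(\ov\Sigma)=L\oplus L'$ for the $(-1)$- and $(+1)$-eigenspaces of $r$. Both are Lagrangian, and $L$ is spanned by the $\gamma_e$. Conjugating a bundle multiplies $c_i$ by $(-1)^i$, and $\rho$ preserves the $\mu_j$-eigenline because $\ov\mu_j^{-1}=\mu_j$. Hence
\begin{equation}\label{signs}
\rho=-1\ \text{ on }\alpha,\ h_j,\ \psi(L),\qquad\rho=+1\ \text{ on }\beta,\ \psi(L').
\end{equation}

\section{A gluing formula}\label{sec:gluing}

\subsection{The formula}

Let $G=\SL_2(\C)$ and $Y=\{(a,b)\in G^2:\tr a=\tr b\}$. Let $Y^\circ\subset Y$ be the open set where $\tr a\neq\pm2$. Consider the following smooth varieties over $Y$, where $\ell$ and $\ell'$ are lines in $\C^2$:
\begin{align*}
R&=\{(a,b,s):s\in G,\ b=sas^{-1}\},\\
\tilde R&=\{(a,b,s,\ell):(a,b,s)\in R,\ a\ell=\ell\},\\
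\St&=\{(a,b,\ell,\ell',\lambda):a|_\ell=\lambda,\ b|_{\ell'}=\lambda\},\\
R^\ab&=\{(a,b,\ell,\ell',\lambda,t):(a,b,\ell,\ell',\lambda)\in\St,\ t:\ell\simeq\ell'\}.
\end{align*}
The variety $R$ glues two local systems on a circle, while $R^\ab$ glues only eigenlines. The dimension of $\St$ is $5$ and that of the others is $6$. The map $\lambda:\St\to\Gm$ is smooth. Everything is $G^2$-equivariant, and we work with equivariant complexes on $Y$.

Let $K$, $K^\ab$ and $S$ be the $!$-direct images on $Y$ of the constant sheaves of $R$, $R^\ab$ and $\St$. The involution $s\mapsto-s$ splits $K$ as $K^+\oplus K^-$. Pulling back along the proper map $\tilde R\to R$, and then pushing forward along the map $\tilde R\to R^\ab$ given by $\ell'=s\ell$ and $t=s|_\ell$, we obtain a morphism
\[\varphi:K^+\to K^\ab.\]

The proper map $\St\to Y$ is a double cover over $Y^\circ$. Its fibers have dimension one in codimension three and dimension two in codimension five, so it is small. Thus $S=S_+\oplus S_-$, where $S_+[5]$ and $S_-[5]$ are the intersection complexes of the trivial and the sign local system of this cover. Since $R^\ab$ is a $\Gm$-torsor over $\St$, there is a triangle
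\begin{equation}\label{gysin}
S[-1]\to K^\ab\to S(-1)[-2]\xrightarrow{\ x\ }S,
\end{equation}
where $x$ is the Euler class.

Let $\nu:\mcY\to[Y/G^2]$ be a morphism of quotient stacks and $\mathcal Q$ a complex on $\mcY$. Let $h:\mcY\to\A^d$ be a morphism having $\tr a$ as one of its coordinates. Define the gluing functor
\[\Phi(-)=h_!(\mathcal Q\otimes\nu^*(-)).\]

\begin{thm}\label{gluing}
In this situation the following hold.
\begin{enumerate}
\item The non-zero perverse cohomology sheaves of $K^+$ are $\pH^6=S_-[5]$ and $\pH^7=S_+(-1)[5]$. The morphism $\varphi$ induces their inclusions into those of $K^\ab$.
\item The operator $x$ maps $\pH^*\Phi(S_\pm)$ to $\pH^*\Phi(S_\mp)$.
\item The map $\pH^m\Phi(K^+)\to\pH^m\Phi(K^\ab)$ is injective for every $m$.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{gluing}}

We omit Tate twists.

(1) The map $R\to Y$ is affine, so $K$ lies in perverse degrees at least $6$. Its non-empty fibers are curves, except over the two points $\pm(1,1)$, where they are $G$. So $K$ lies in perverse degrees at most $7$.

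Over $Y^\circ$, we have $\tilde R=R^\ab$. This is a double cover of $R$ whose deck transformation inverts the torus $\Gm$. Hence, over $Y^\circ$, $\varphi$ identifies $\pH^6(K^+)$ with $S_-[5]$ and $\pH^7(K^+)$ with $S_+[5]$. As these two perverse sheaves are simple, they are the images of $\pH^6(\varphi)$ and $\pH^7(\varphi)$ on all of $Y$. Define $K_1$ by a triangle
\[S_-[-1]\to K_1\to S_+[-2]\to S_-,\]
whose last arrow is the corresponding component of $x$. Comparing it with the truncation triangle of $K^+$ gives a morphism $\varphi_1:K^+\to K_1$ that induces the above maps on perverse cohomology. We must show that $\varphi_1$ is an isomorphism.

Where $a$ and $b$ are both non-central, both complexes have two ordinary cohomology sheaves. The one in degree one is the extension by zero of the sign local system. The one in degree two is constant; for $K^+$ this holds because $R/\pm1$ is smooth with connected fibers over this locus. So $\varphi_1$ is an isomorphism there, since it is one over $Y^\circ$.

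Where exactly one of $a$ and $b$ is central, the fiber of $R$ is empty. The variety $Y$ is smooth at such a point and the fiber of $\St$ is $\mathbb P^1$. So the stalks of $S_+$ and $S_-$ are $H^0(\mathbb P^1)$ and $H^2(\mathbb P^1)$. The class $x$ identifies them, and the stalk of $K_1$ vanishes too.

The cone of $\varphi_1$ is therefore supported at $\pm(1,1)$. At these points, the stalks of $S$ lie in degrees at most $4$ and its costalks in degrees at least $6$. Hence the stalks of $K_1$ lie in degrees at most $6$ and its costalks in degrees at least $7$. The stalk of $K$ is $H^*_c(G)$, in degrees at most $6$. To find its costalk, use the exponential map to replace $a$ and $b$ by elements of $\mathfrak{sl}_2$. The resulting complex is equivariant for dilations, so its costalk at the origin is $H^*_c(\mathfrak{sl}_2\times G)$, in degrees $9$ and $12$. Thus the cone has stalks in degrees at most $6$ and costalks in degrees at least $7$. For a complex with finite support these agree, so the cone is zero.

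(2) The deck transformation of $\St$ over $Y^\circ$ replaces each eigenline by the other one, which is its dual. So it changes the sign of $x$, and the components $S_\pm\to S_\pm[2]$ of $x$ vanish over $Y^\circ$. They therefore factor through the counit $i_*i^!S[2]\to S[2]$, where $i$ is the inclusion of $Y\setminus Y^\circ$. It is enough to prove that $\Phi$ of this counit vanishes on perverse cohomology.

As $\lambda$ is smooth, the counit is the direct image from $\St$ of the pull-back of the Gysin morphism $\Q_{\{\pm1\}}\to\Q_{\Gm}[2]$. By base change, $\Phi(S)=\pi_*F$, where $F$ is a complex on $\Gm\times\A^{d-1}$ and $\pi$ is the finite map given by $\lambda\mapsto\lambda+\lambda^{-1}$. By the projection formula, $\Phi$ of the counit is $\pi_*$ of
\[F\otimes\Q_\Delta\to F[2],\qquad\Delta=\{\lambda=\pm1\}.\]
This morphism is natural in $F$, and restriction to the divisor $\Delta$ has perverse amplitude $[-1,0]$. So $\pH^m(F\otimes\Q_\Delta)$ is a quotient of $\pH^m((\ptau_{\leq m+1}F)\otimes\Q_\Delta)$. Its image in $\pH^{m+2}F$ is then contained in the image of $\pH^{m+2}(\ptau_{\leq m+1}F)=0$. Since $\pi_*$ is exact, (2) follows.

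(3) By \eqref{gysin}, $\pH^*\Phi(K^\ab)$ is an extension of the kernel of $x$ on $\pH^*\Phi(S)$ by its cokernel. By (1), $\pH^*\Phi(K^+)$ is, compatibly, an extension of the kernel of $x:\pH^*\Phi(S_+)\to\pH^*\Phi(S_-)$ by its cokernel. By (2), the latter kernel and cokernel are direct summands of the former ones. \qed

\section{The case of pants decompositions}\label{sec:pants}

\subsection{Setup}

Orient the curves $\gamma_e$. Let $\mcY$ be the stack of local systems on the disjoint union of the pairs of pants, with the prescribed monodromy at $\partial\Sigma$ and $o$, and with equal traces on the two sides of each $\gamma_e$. It has maps $h:\mcY\to\mcA$ and $\nu_e:\mcY\to[Y/G^2]$. The stack obtained by gluing is a $\{\pm1\}$-gerbe over $X$. So base change gives
\[f_!\Q=h_!\bigotimes_{e\in E}\nu_e^*K=\bigoplus_{Z\subset E}\mcK_Z,\]
where $\mcK_Z$ is formed with $K^-$ for $e\in Z$ and with $K^+$ for $e\in E':=E\setminus Z$. Define $\mcK^\ab_Z$ in the same way, with $K^\ab$ in place of $K^+$. Applying Theorem \ref{gluing}(3) to one edge at a time, we get injections
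\begin{equation}\label{injection}
\pH^m(\mcK_Z)\hookrightarrow\pH^m(\mcK_Z^\ab).
\end{equation}
They commute with $\Gamma$, which acts on $\mcA$ by changes of sign. They also commute with the Dehn twists, which act by $s\mapsto sa$ on $R$ and by $t\mapsto\lambda t$ on $R^\ab$.

The element of $\Gamma$ dual to $\gamma_e$ changes the sign of the gluing $s$ at $e$. Hence $H^*_c(X)_\kappa=H^*_c(\mcA,\mcK_Z)_\kappa$, where $Z$ is the set of edges on whose dual class $\kappa$ is non-trivial. The boundary of a pair of pants is null-homologous, and so are the components of $\partial\Sigma$ in $\ov\Sigma$. So each vertex meets this $Z$ in zero or two half-edges. We only consider such $Z$. Let $V_Z$ be the set of vertices that it meets; then $|V_Z|=|Z|$.

\subsection{The stratification}

The eigenvalues $\lambda_e$ lift $\mcK^\ab_Z$ to a complex on $\{\pm1\}^Z\times\Gm^{E'}$. Call $\pi$ the finite map from this space to $\mcA$. Give $\ft=\Q^{E'}$ its standard inner product, and use it to identify characters and cocharacters of $\Gm^{E'}$.

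\begin{prop}\label{strata}
The complex $\mcK_Z^\ab$ is an iterated extension of complexes $\pi_*\mcK_\sigma$, coming from the strata $\sigma$ of a stratification preserved by $\Gamma$ and $D$. Each stratum determines a subset $I\subset V\setminus V_Z$ and linearly independent characters $\chi_v\in\Z^{E'}$, for $v\in I$, with the following properties.
\begin{enumerate}
\item The support $T_\sigma$ of $\mcK_\sigma$ is defined by equations $\chi_v(\lambda)=c_v$, with $|c_v|=1$. Its dimension is $u=d-|Z|-|I|\geq g-1$.
\item Let $U\subset\ft$ be the common kernel of the $\chi_v$. The cohomology sheaves of $\mcK_\sigma$ are
\[\mathcal H^{2d-j}(\mcK_\sigma)=\mcL|_{T_\sigma}\otimes\Lambda^j(\ft/U^\perp)(j-d),\]
where $\mcL$ is a rank one local system with trivial square, which is trivial if $Z=\emptyset$.
\item If $u>g-1$, then $H^*_c(T_\sigma,\mcL)_\kappa=0$ for every $\kappa\neq1$.
\end{enumerate}
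\end{prop}
\begin{proof}
Consider first a vertex $v\notin V_Z$. Each of its three boundary circles carries an eigenline; on $\partial\Sigma$ we take the $\mu_j$-eigenline. Trivialize the local system on one of the two hexagons. We obtain matrices with $g_1g_2g_3=\varepsilon_v$ and lines $\ell_i$ with $g_i|_{\ell_i}=\lambda_i$. Here $\varepsilon_v=\varepsilon$ if $v$ contains $o$, and $\varepsilon_v=1$ otherwise. Each $\lambda_i$ is a $\mu_j$ or a $\lambda_e^{\pm1}$, with opposite exponents on the two sides of $\gamma_e$. Stratify by the coincidences among the lines. For fixed $(\lambda_1,\lambda_2,\lambda_3)$ we find:
\[
\begin{array}{c|c|c}
\text{lines}&\text{equation}&\text{stack of solutions}\\ \hline
\text{pairwise distinct}&\text{none}&B\{\pm1\}\\
\ell_1=\ell_2\neq\ell_3\ \text{(and permutations)}&\lambda_1\lambda_2\lambda_3^{-1}=\varepsilon_v&[\A^1/\Gm]\\
\ell_1=\ell_2=\ell_3&\lambda_1\lambda_2\lambda_3=\varepsilon_v&[\A^2/(\Gm\ltimes\mathbb G_a)]
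\end{array}
\]
Indeed, in the first row let the lines be spanned by $(1,0)$, $(0,1)$ and $(1,1)$. If $y_1$ and $y_2$ are the free off-diagonal entries of $g_1$ and $g_2$, the condition on $g_3$ reads
\[\lambda_1^{-1}(y_2+\lambda_2)=\varepsilon_v\lambda_3^{-1}=\lambda_1\lambda_2^{-1}+y_1(y_2+\lambda_2),\]
and has a unique solution. In the second row, $g_3$ is diagonal and the corner of the triangular matrix $g_1$ is free. In the third, the corners of $g_1$ and $g_2$ are free. Note that in the last two rows the weight of $\Gm$ on $\ell_i$ is the exponent of $\lambda_i$ in the equation.

Now let $v\in V_Z$, with its first two half-edges in $Z$. The complex $K^-$ vanishes wherever the centralizer of $a$ is connected. So it is supported on the pairs of non-central elements of trace $\pm2$. There it equals $(\mathcal E\boxtimes\mathcal E)(-1)[-2]$, where $\mathcal E$ is the non-trivial equivariant rank one local system on the conjugacy class. Where the upper right entry is non-zero, $\mathcal E$ is the Kummer local system of the square root of this entry. Thus the vertex carries $\mathcal E(g_1)\otimes\mathcal E(g_2)$, and there are two cases.

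If $g_1$ preserves $\ell_3$, so does $g_2$. For fixed $(\lambda_3,\ell_3)$, their corners range over $\Gm^2$, on which the local system is non-trivial. This locus contributes zero, and we discard it. Otherwise we may take
\[g_1=\pm\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad g_3=\begin{pmatrix}\lambda_3^{-1}&0\\y&\lambda_3\end{pmatrix}.\]
The trace of $g_2$ determines $y$, and the upper right entry of $g_2$ is $\pm\lambda_3^{-1}$. So this locus behaves like the first row of the table, and carries the Kummer local system of $\lambda_3^{1/2}$. Let $\mcL$ be the product of these local systems over $V_Z$.

A stratum $\sigma$ is a choice of coincidences at every $v\notin V_Z$; we ignore the empty ones. Let $I$ be the set of vertices with an equation, and write that equation as $\chi_v(\lambda)=c_v$. Suppose that $\sum n_v\chi_v=0$ over some field, and put $n_v=0$ for $v\notin I$. Then $n_v=\pm n_{v'}$ for adjacent vertices. As the graph is connected, a non-trivial relation forces $I=V$. Over $\Q$ we may then assume that all $n_v=\pm1$. The product of the equations raised to the powers $n_v$ then contradicts \eqref{generic}. So the $\chi_v$ are independent over $\Q$, and over every field if $I\neq V$. Since $|Z|+|I|\leq|V|=d-g+1$, this proves (1).

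The gluings $t_e$ form a $\Gm^{E'}$-torsor over the product of the above stacks. The group $\Gm$ at $v\in I$ acts on it through the cocharacter $\chi_v$. Thus the stratum is smooth over $T_\sigma$ of relative dimension $|E'|$. Up to affine spaces and finite or unipotent stabilizers, it is a torsor under the torus $\Gm^{E'}/\operatorname{Im}\Gm^I$, whose first homology is $\ft/U^\perp$. Poincar\'e duality on the fibers gives (2), after including the shifts and twists of the factors $K^-$.

Finally, $u>g-1$ means that $I\neq V\setminus V_Z$. Then the $\chi_v$ span a saturated lattice. If $Z=\emptyset$, it follows that $T_\sigma$ is connected; $\Gamma$ acts on it by translations, hence trivially on cohomology. Let $Z\neq\emptyset$. Write $\partial v\in(\Z/2)^{E'}$ for the sum of the half-edges at $v$, so that $\chi_v\equiv\partial v$. The local system $\mcL$ corresponds to $\sum_{v\in V_Z}\partial v$. If it were trivial on a component of $T_\sigma$, we would have $\sum_{v\in V_Z\cup J}\partial v=0$ for some $J\subset I$. This is impossible: $V_Z\cup J$ is a non-empty proper subset of $V$, so some edge leaves it, and that edge is not in $Z$. Hence $H^*_c(T_\sigma,\mcL)=0$.
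\end{proof}

\begin{coro}\label{weights}
A simple constituent of $\pH^m(\mcK_Z^\ab)$ or $\pH^m(\mcK_Z)$ whose support has dimension $u$ is pure of weight $2m-2d-u$. The long exact sequences of perverse cohomology associated with the stratification break into short exact sequences.
\end{coro}
\begin{proof}
The sheaf in Proposition \ref{strata}(2) contributes in perverse degree $m=2d+u-j$, with weight $u+2(d-j)$. Together with \eqref{injection}, this gives the first claim. So no constituent occurs in two different degrees, and the connecting maps vanish.
\end{proof}

\subsection{Proof of Theorem \ref{parity}}

Take $Z=\emptyset$. The involution $\rho$ acts on $R$, $\tilde R$ and $R^\ab$ by sending $(a,b,\lambda)$ to $(\ov a^{-1},\ov b^{-1},\ov\lambda^{-1})$ and conjugating the remaining data. It preserves their orientations, so \eqref{injection} is $\rho$-equivariant. It also preserves each stratum, because the condition $\ell_i=\ell_j$ can be tested by parallel transport along the seam joining the two circles.

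Say that a $\rho$-equivariant perverse sheaf on $\mcA$ has sign $s$ if $\rho$ acts by $s$ on $H^*_c(\mcA,A)$ for each of its equivariant subquotients $A$. This property passes to subquotients. It also passes to extensions, since $\rho$ is an involution.

Consider $\pH^m(\pi_*\mcK_\sigma)$, with $m=2d+u-j$. It is semisimple, so its sign can be read from its own cohomology. The space $T_\sigma$ retracts onto its intersection with the compact torus, which $\rho$ fixes pointwise. Hence $\rho$ acts trivially on $H_*(T_\sigma)$, and by $(-1)^u$ on $H^*_c(T_\sigma)$. The fibers have complex dimension $d$, and $\rho$ acts by $-1$ on their first homology $\ft/U^\perp$. This contributes $(-1)^{d+j}$. The sign is therefore $(-1)^{u+d+j}=(-1)^{m+d}$.

It follows that $\pH^m(\mcK_\emptyset^\ab)$ has sign $(-1)^{m+d}$, and so does $\pH^m(\mcK_\emptyset)$. Now use \eqref{ss}, with $m=3d-q$, noting that $\rho$ preserves the orientation of $X$. \qed

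\section{Invariant cohomology of rank two character varieties}\label{sec:inv}

In this section we prove Theorem \ref{main} for $H=H^*(X)^\Gamma$. Say that an operator on $H$ has order $t$ if it maps $P_q$ into $P_{q+t}$ for all $q$.

\begin{lema}\label{improve}
If $\phi$ has order $t$ and $\rho\phi=(-1)^{t+1}\phi\rho$, then $\phi$ has order $t-1$.
\end{lema}
\begin{proof}
By Theorem \ref{parity}, the induced map $\gr^P_q\to\gr^P_{q+t}$ equals its negative.
\end{proof}

\subsection{Flips}

\begin{lema}\label{flip}
Two pants decompositions adapted to $r$ that share $d-1$ curves define the same filtration $P$ on $H$.
\end{lema}
\begin{proof}
Let $P'$ be the perverse filtration of the map $X\to\A^{d-1}$ given by the common traces. The projection $\A^d\to\A^{d-1}$ is affine with one-dimensional fibers, so its direct image has perverse amplitude $[-1,0]$. Hence, for either decomposition,
\[P_q\subset P'_{q+1}\subset P_{q+1}.\]
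Let $H^s$ be an eigenspace of $\rho$ and take $q$ with $(-1)^q=s$. By Theorem \ref{parity}, $P_q\cap H^s=P_{q+1}\cap H^s$. So both are equal to $P'_{q+1}\cap H^s$. Thus $P'$ and $\rho$ determine $P$.
\end{proof}

Let $\fu=\Sym^2L\subset\operatorname{Lie}\Sp$ be the nilradical of the stabilizer of $L$. It acts on $H$ by derivations.

\begin{lema}\label{nilradical}
Every element of $\fu$ has order $-1$.
\end{lema}
\begin{proof}
Glue the hexagons along a spanning tree of the dual graph, and collapse each resulting seam to a point. We obtain a triangulated polygon with $2g+k$ sides. Every triangulation of this polygon doubles to a pants decomposition adapted to $r$. (We draw its curves away from $o$; the choice only affects the signs of the traces.) Any two triangulations are related by flips, so they all define the same $P$ by Lemma \ref{flip}.

Let $\delta$ be the double of a side or a diagonal. It belongs to one of these decompositions. The Dehn twist along $\delta$ commutes with the corresponding trace map, and therefore preserves $P$. Its logarithm on $H$ is the element $[\delta]^2$ of $\fu$. It has order $0$ and anticommutes with $\rho$, so it has order $-1$.

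Number the vertices of the polygon cyclically, and let $s_i\in L$ be the sum of the classes of the doubles of the first $i$ sides. The segment from vertex $i$ to vertex $j$ doubles to a curve of class $s_j-s_i$. The $s_i$ span $L$ and $s_0=0$. By polarization, the squares $(s_j-s_i)^2$ span $\Sym^2L$.
\end{proof}

\subsection{Tautological classes}

\begin{prop}\label{orders}
Multiplication by $\alpha$, $h_j$ or an element of $\psi(L)$ has order $1$. Multiplication by $\beta$ or an element of $\psi(L')$ has order $2$.
\end{prop}
\begin{proof}
For $\alpha$, $h_j$ and $\psi(L')$, combine \eqref{trivial}, \eqref{signs} and Lemma \ref{improve}.

The operator $N$ acts on $H$ as $\sum_e[\gamma_e]^2\in\fu$. This form is definite because the $\gamma_e$ span $L$, so $N$ maps $L'$ isomorphically onto $L$. Multiplication by $\psi(Nc)$ is the commutator of $N$ with multiplication by $\psi(c)$. By Lemma \ref{nilradical}, it has order $1$ for $c\in L'$.

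The Chern class $\beta$ defines morphisms of mixed Hodge modules $\pH^m(\mcK_\emptyset)\to\pH^{m+4}(\mcK_\emptyset)(2)$. By Corollary \ref{weights}, constituents of the source and the target with the same support have different weights. So these morphisms vanish, and $\beta$ has order $3$ by \eqref{ss}. As it commutes with $\rho$, it has order $2$.
\end{proof}

Grade $H$ by giving $\alpha$, $h_j$ and $\psi(L)$ level $1$, and $\beta$ and $\psi(L')$ level $2$. This is well defined. Indeed, the level is $(n+w)/2$, where $n$ is the degree and $w$ is the weight for the cocharacter of $\Sp$ with weights $-1$ on $L$ and $1$ on $L'$. Let $H_{(q)}$ be the part of level $q$. Since $N:L'\simeq L$, this cocharacter and $N$ belong to an $\mathfrak{sl}_2$-triple. Together with Proposition \ref{orders} and the fact that $1\in P_0$, this gives
\begin{equation}\label{inclusion}
\Wl_{2q}H=\Wl_{2q+1}H=\bigoplus_{q'\leq q}H_{(q')}\subset P_qH.
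\end{equation}
By \eqref{signs}, $\rho$ acts on $H_{(q)}$ by $(-1)^q$.

\subsection{The opposite inclusion}

The socle of $H$ is the annihilator of its elements of positive degree. Let $\Lambda^l_0$ be the primitive part of $\Lambda^lH_1(\ov\Sigma)$.

\begin{lema}\label{socle}
An irreducible $\Sp$-constituent of the socle of $H$ in degree $n$ is either $\Lambda_0^{2d-n}$, or is trivial with $n=2d-2$.
\end{lema}
\begin{proof}
Take $C$ very general, so that the Hodge group of $H^1(C)$ is $\Sp$. By Theorem \ref{known}(1), the Hodge structure on $H$ is then given by its $\Sp$-action and its grading. So the filtration of Theorem \ref{known}(3) and the description of its graded pieces are $\Sp$-equivariant. It suffices to examine the socle of each $H$-module $H^*(F)^\Gamma$.

For $F=\mathcal N$, the restriction is surjective. By Poincar\'e duality, the socle is the top cohomology, which is a trivial representation in degree $2d$.

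For the other loci, $H^*(F)^\Gamma=H^*(\Sym^mC)$. By \eqref{restriction} and Poincar\'e duality, the socle embeds in the dual of
\[H^*(\Sym^mC)/(b\eta-\theta,\ \eta\,\xi(c)).\]
As $b\neq0$, this ring is a quotient of $\Lambda^*H^1(C)/(\theta H^1(C))$. The latter is $\Lambda_0^l$ in each degree $l$, with one more trivial summand for $l=2$. Degree $l$ is dual to degree $2m-l$ on $\Sym^mC$, which contributes to degree $2d-l$ of $H$.
\end{proof}

Let $J=\bigoplus_q(H_{(q)}\cap P_{q-1})$. By \eqref{inclusion}, Theorem \ref{main} holds for $H$ if $J=0$. The space $J$ is graded by degree and level. By Proposition \ref{orders} it is an ideal, and by Lemma \ref{nilradical} it is stable under $\fu$.

Suppose that $J\neq0$. Choose a non-zero homogeneous $z\in J$ of maximal degree $n$ and, among these, of minimal level $q$. Then $z$ lies in the socle and is killed by $\fu$. The $\fu$-invariants of $\Lambda^l_0$ are $\Lambda^lL$, of weight $-l$. By Lemma \ref{socle}, either $q=n-d$, or $n=2d-2$ and $q=d-1$. In both cases $q\leq n-d+1$. Now $z\in P_{q-1}$ and $\rho z=(-1)^qz$, so $z\in P_{q-2}$ by Theorem \ref{parity}. But $P_{q-2}H^n=0$ by \eqref{trivial}, a contradiction. \qed

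\section{Isotypic contributions and Hodge numbers}\label{sec:var}

\subsection{Preparations}

Fix $\kappa\neq1$ and the associated set $Z$, and put $u=g-1$. For $\mcK=\mcK_Z$ or $\mcK_Z^\ab$, define
\[E^{i,j}(\mcK)=H_c^{u-i}\big(\mcA,\pH^{2d+u-j}(\mcK)\big)_\kappa.\]
By Proposition \ref{strata}(3), only the constituents with $u$-dimensional support have cohomology with a non-zero $\kappa$-part. In position $(i,j)$, that cohomology has total degree $2d+2u-i-j$ and is pure of weight $2(d+u-i-j)$. So the degree determines the weight, and all connecting maps and differentials between such groups vanish.

This has three consequences. The $\kappa$-parts of the perverse spectral sequences degenerate. The map $E^{i,j}(\mcK_Z)\to E^{i,j}(\mcK_Z^\ab)$ given by \eqref{injection} is injective. And, by Corollary \ref{weights}, $E^{i,j}(\mcK_Z^\ab)$ has a filtration with graded pieces
\begin{equation}\label{pieces}
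H_0(T_\sigma,\mcL)_\kappa\otimes\Lambda^iU\otimes\Lambda^j(\ft/U^\perp),\qquad\dim T_\sigma=u.
\end{equation}
In particular, $E^{i,j}(\mcK_Z)$ is dual to $\gr^P_qH^{p+q}(X)_\kappa$, for $p=d-u+i$ and $q=d-u+j$.

\begin{lema}\label{twist}
The operator $N$ induces maps $E^{i,j}\to E^{i-1,j+1}$. For $i\geq j$, the map $N^{i-j}:E^{i,j}(\mcK_Z)\to E^{j,i}(\mcK_Z)$ is injective.
\end{lema}
\begin{proof}
The square of a Dehn twist acts trivially on $K^-$, because $a^2$ is unipotent on its support. For $e\in E'$ it multiplies $t_e$ by $\lambda_e^2$. This is homotopic to the identity locally over the base, where $\log\lambda_e$ is defined. Morphisms of perverse sheaves are determined locally, so $D^2$ acts trivially on $\pH^*(\mcK_Z^\ab)$, and hence on $\pH^*(\mcK_Z)$. This gives the first claim.

On a stratum, $D^2$ changes a loop in $T_\sigma$ of class $y\in U$ by the loop of class $2y$ in the fiber. So $N$ acts on \eqref{pieces} as the derivation induced by $U\subset\ft\to\ft/U^\perp$. This linear map is an isomorphism, since the inner product is definite. The derivation is therefore part of an $\mathfrak{sl}_2$-triple with weights $i-j$. Thus $N^{i-j}$ is an isomorphism on each piece \eqref{pieces}, and so on $E^{i,j}(\mcK_Z^\ab)$. Restrict it to $E^{i,j}(\mcK_Z)$.
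\end{proof}

\subsection{Isotypic contributions}

\begin{lema}\label{symmetry}
For all $i$ and $j$, $\dim E^{i,j}(\mcK_Z)=\dim E^{j,i}(\mcK_Z)$.
\end{lema}
\begin{proof}
Let $F$ be the complex on $\{\pm1\}^Z\times\Gm^{E'}$ obtained by using $\St$ instead of $R^\ab$ at every $e\in E'$, that is, by forgetting the $t_e$. The group $\Omega=\{\pm1\}^{E'}$ acts on this space by inverting coordinates, and on $\ft$ by signs. The map $\St\to Y\times_{\A^1}\Gm$ is a small resolution, so $F$ is $\Omega$-equivariant. At each edge, the eigenspaces of this action on $S$ are $S_+$ and $S_-$. The Euler classes $x_e$ make $\pH^*(F)$ a module over $\Sym\ft$. This structure is $\Omega$-equivariant by Theorem \ref{gluing}(2). Everything commutes with $\Gamma$.

Let $T$ be a $u$-dimensional component of some $T_\sigma$, with rational tangent space $U_T\subset\ft$. Let $F_T$ be the part of $\gr^W\pH^*(F)$ with strict support $T$. By the table in the proof of Proposition \ref{strata}, a stratum contributes $\mcL|_{T_\sigma}\otimes H_*(B\Gm^I)$ to the cohomology sheaves of $F$, with a shift and a twist that depend only on $Z$. These sheaves lie in even degrees, so contributions with the same support cannot cancel. The algebra $\Sym\ft$ acts on them by cap product, through the map $\ft\to H^2(B\Gm^I)$ given by the $\chi_v$. This map is an isomorphism on $U^\perp$.

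Hence $F_T$ is an iterated extension of cofree $\Sym U_T^\perp$-modules, all cogenerated in the same degree. So
\[F_T\simeq M_T\otimes(\Sym U_T^\perp)^\vee,\]
equivariantly for the stabilizer of $T$, where the top-degree part $M_T$ is a sum of copies of $\mcL|_T$.

We now compute in the equivariant Grothendieck group of mixed Hodge modules, one weight at a time. Let $\mathbb L=[\Q(-1)]$. Theorem \ref{gluing}(1) says that $[K^+]=\mathbb L[S_+]-[S_-]$. Therefore
\[[\mcK_Z]=\mathbb L^{|E'|}\Big(\pi_*[F]\cdot\sum_j(-\mathbb L)^{-j}[\Lambda^j\ft]\Big)^\Omega.\]
Use $\ft=U_T\oplus U_T^\perp$, the self-duality of $U_T^\perp$, and the exactness of its Koszul complex. They give
\[[F_T]\cdot\sum_j(-\mathbb L)^{-j}[\Lambda^j\ft]=[M_T]\cdot\sum_j(-\mathbb L)^{-j}[\Lambda^jU_T].\]
By Corollary \ref{weights}, the weight of a constituent with $u$-dimensional support determines its perverse degree. So the sum of such constituents of $\pH^{2d+u-j}(\mcK_Z)$ is, up to a Tate twist,
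\[\Big(\pi_*\bigoplus_TM_T\otimes\Lambda^jU_T\Big)^\Omega.\]
Taking cohomology, we find
\[\dim E^{i,j}(\mcK_Z)=\dim\Big(\bigoplus_TH_0(T,M_T)\otimes\Lambda^iU_T\otimes\Lambda^jU_T\Big)^\Omega_\kappa,\]
which is symmetric in $i$ and $j$.
\end{proof}

By Lemmas \ref{twist} and \ref{symmetry}, $N^{i-j}:E^{i,j}(\mcK_Z)\to E^{j,i}(\mcK_Z)$ is an isomorphism for $i\geq j$. Dually, on $H^*(X)_\kappa$ we have $NP_q\subset P_{q-1}$, and $N^{q-p}:\gr^P_qH^{p+q}\to\gr^P_pH^{p+q}$ is an isomorphism for $q\geq p$. These properties characterize the monodromy filtration. Together with Section \ref{sec:inv}, this proves Theorem \ref{main}. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{hodge}]
Every component of the limit curve is rational and has three special points. So the limit of $H^1(C_t)$ is of Hodge--Tate type. The same holds for an \'etale double cover of $C_t$: over each pair of pants it has non-trivial monodromy around zero or two boundary circles, so its pieces have genus zero.

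After a finite base change, Theorem \ref{known} shows that $H^n(\Dol)_\kappa$ is an iterated extension of Tate twists of subquotients of tensor powers of these variations. So its limit is of Hodge--Tate type. The limit Hodge filtration has the same ranks as the original one \cite{Sch}. Hence $\dim\gr^{\Wl}_{2q}H^{p+q}_\kappa=h^{q,p}(\Dol)_\kappa=h^{p,q}(\Dol)_\kappa$, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lefschetz}]
Only multiplicativity remains. The operator $N$ is a derivation of $H^*(X)$. Monodromy filtrations are compatible with tensor products and with maps that commute with $N$. So $\Wl$ is multiplicative, and by Theorem \ref{main} so is $P$.
\end{proof}

\end{document}
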